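\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Pb}{\mathbf{P}}
\newcommand{\Eb}{\mathbf{E}}
\newcommand{\Cl}{\mathcal{C}}
\newcommand{\Gi}{\mathcal{G}}
\newcommand{\La}{\mathcal{L}}

\begin{document}

\title{Facets of the Ising crystal force rigid interfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Ising model on $\Z^d$, $d\ge3$, at an arbitrary temperature below
the critical one. We show that every direction in which the surface tension is
not differentiable carries Gibbs states whose interface stays in a slab, of
width at most inversely proportional to the size of the corresponding face of
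the Wulff crystal. In particular, the three-dimensional Dobrushin interface is
rigid whenever the crystal has a horizontal facet, and hence whenever the step
free energy is positive.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper shows that a flat piece on the boundary of the equilibrium crystal of
the Ising model is always accompanied by a microscopically rigid interface.

The basic example is the horizontal interface in $\Z^3$. Let $m_n$ be the
expected spin at the origin in the box $[-n,n]^{d-1}\times[-n,n-1]$, when the
spins outside the box are $+1$ at heights $x_d\ge0$ and $-1$ at heights $x_d<0$.
For $d=3$ this interface is believed to undergo a roughening transition strictly
below the critical temperature. Three criteria are in use to describe the phase
in which it is not rough:
\begin{enumerate}[(a)]
\item the step free energy $\tau_{\rm step}$ is positive;
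\item the Wulff crystal has a horizontal facet;
\item $\inf_n m_n>0$, so that the limiting Gibbs state is not translation
invariant.
\end{enumerate}
Property (c) was proved at low temperature by Dobrushin \cite{D72}, and below
the critical temperature of the planar model by van Beijeren \cite{vB75}.
Bricmont, El Mellouki and Fr\"ohlich \cite{BEF86} proved that (a) implies (b),
and (a) is known in van Beijeren's range. Miracle-Sol\'e \cite{M95} described
the facet at low temperature. The three criteria are expected to define the same
temperature; see \cite{BFL82,BEF86,M95,BSS05,P09} for discussions. To our
knowledge, however, no implication between the thermodynamic criteria (a), (b)
and the microscopic criterion (c) was available. We prove that (b) implies (c)
at every temperature, and we obtain a similar statement in every direction.

\smallskip

We now describe the setting. Fix $d\ge3$ and an inverse temperature
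$\beta>\beta_c(d)$, and let $m^*>0$ be the spontaneous magnetization. For a
finite $\Lambda\subset\Z^d$, let $E(\Lambda)$ be the set of nearest-neighbour
edges with at least one endpoint in $\Lambda$. A set $A\subset\Z^d$ defines the
boundary condition which is $+1$ on $A\setminus\Lambda$ and $-1$ on the rest of
$\Z^d\setminus\Lambda$. Summing over the configurations with these boundary
values, put
$$
Z_\Lambda(A):=\sum_\sigma\exp\Big(\beta\sum_{xy\in E(\Lambda)}\sigma_x\sigma_y\Big),
\qquad
f_\Lambda(A):=\log\frac{Z_\Lambda(\Z^d)}{Z_\Lambda(A)}.
$$
Write $H(p,t):=\{x\in\Z^d: p\cdot x+t\ge0\}$. For $p\in\R^d$ with $p_d=1$, the
\emph{surface tension} is
\begin{equation}\label{tau}
\tau(p):=\lim_{N\to\infty}N^{1-d}f_{(0,N)^{d-1}\times[-h_N,h_N)}\big(H(p,0)\big),
\qquad h_N\ge2|p|_1N.
\end{equation}
The limit does not depend on the choice of $h_N$, and $\tau$ extends to a norm
on $\R^d$ with the symmetries of the lattice \cite{LP81,MMR92}. The \emph{Wulff
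crystal} $W:=\{x: x\cdot p\le\tau(p)\text{ for all }p\}$ is the limit shape of a
large droplet \cite{B99,CP00}. Its face with outer normal $p$ is the
subdifferential of $\tau$ at $p$. The $\ell^\infty$-diameter of this face is
$$
\kappa(p):=\max_{1\le i\le d}\big(\partial_i^+\tau(p)-\partial_i^-\tau(p)\big),
$$
where $\partial_i^\pm$ are one-sided derivatives. Thus $\kappa(p)>0$ exactly
when $\tau$ is not differentiable at $p$.

Our main result is the following.

\begin{theorem}\label{main}
Let $d\ge3$ and $\beta>\beta_c(d)$. Let $p\in\R^d$ satisfy $|p|_\infty=1$ and
$\kappa:=\kappa(p)>0$. Then there is a family $(\mu_t)_{t\in\R}$ of Gibbs states
such that:
\begin{enumerate}[(i)]
\item $\mu_t$ is stochastically non-decreasing in $t$;
\item for $z\in\Z^d$, the law of $(\sigma_{x+z})_x$ under $\mu_t$ is
$\mu_{t+p\cdot z}$;
\item for every $\varepsilon>0$ there is $M$, depending only on $d$, $\beta$ and
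$\varepsilon$, for which
\begin{align*}
\mu_t(\sigma_x)&\ge m^*-\varepsilon &&\text{if } p\cdot x+t\ge M/\kappa,\\
\mu_t(\sigma_x)&\le-m^*+\varepsilon &&\text{if } p\cdot x+t\le-M/\kappa.
\end{align*}
\end{enumerate}
\end{theorem}

In particular, $W$ is strictly convex at any temperature at which all Gibbs
states are translation invariant. In the horizontal direction we obtain an
inequality between the order parameters of (b) and (c).

\begin{theorem}\label{dob}
Let $d\ge3$ and $\beta>\beta_c(d)$. There is $c=c(d,\beta)>0$ such that
$$
m_n\ge c\,\kappa(e_d)\qquad\text{for every }n\ge1.
$$
\end{theorem}

For $d=3$, the inequality of \cite{BEF86} (see also \cite[(1.7)]{P09}) gives
$\kappa(e_3)\ge2\tau_{\rm step}$. Hence $m_n\ge2c\,\tau_{\rm step}$, and
(a)$\Rightarrow$(b)$\Rightarrow$(c) for all $\beta>\beta_c$. We do not prove the
reverse implications, nor the existence of a roughening transition.

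For $d\ge4$, Jiang and Lang \cite{JL26} have recently proved (c) for all
$\beta>\beta_c$. Their proof uses the infrared bound, and concerns coordinate
directions in dimension at least four. For the height function dual to the
planar XY model, the relation between the phase transition and differentiability
of the surface tension is studied in \cite{DL26}. Theorem~\ref{main} may also be
read as a positive temperature counterpart of the existence of plane-like
minimizers in periodic media \cite{CdlL01,CdlL05}. There no hypothesis on the
direction is needed, and non-differentiability is related to gaps between the
minimizers \cite{AB06}.

\smallskip

The proof rests on a sharp bound for the cost of pinning. We show that forcing
the interface to be flat along a vertical hyperplane costs a bounded free energy
per unit of $(d-2)$-dimensional volume, in every direction and whether or not
the interface is rough. First we freeze the spins of the hyperplane according to
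a \emph{typical} trace of the interface. Then we take all translates of this
trace and replace them by their unions and intersections. This does not increase
the free energy, and it produces flat traces. Such an uncrossing is classical
for submodular functions \cite{L83}, and related arguments are used for periodic
minimal surfaces in \cite{CdlL01,CT09}. Now pin the interface along two distant
hyperplanes. Displacing it in between by an average amount $b$ costs at least
$\kappa b-C$, and so $b$ is at most of order $1/\kappa$.

The main difficulty is that the errors must be bounded independently of the size
of the system. A logarithmic loss would be fatal, since a rough interface in
$\Z^3$ is expected to have only logarithmic variance. Moreover, no cluster
expansion is available near $\beta_c$. We work instead with the coarse graining
of Pisztora \cite{P96} and Bodineau \cite{B05} and with the mixing theorem of
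Duminil-Copin, Goswami and Raoufi \cite{DGR20}, and we control the interface at
all scales at once.

\smallskip

Section~\ref{tools} collects known facts about $f_\Lambda$. In
Section~\ref{size} we estimate the size of the interface, and in
Section~\ref{freeze} the cost of freezing its trace. Theorems~\ref{main}
and~\ref{dob} are proved in Sections~\ref{mainsec} and~\ref{dobsec}. Two local
estimates are proved in an appendix.

\section{The free energy of a boundary condition}\label{tools}

The letters $C$ and $c$ denote positive constants that depend only on $d$ and
$\beta$, unless otherwise stated. Distances and diameters refer to
$|\cdot|_\infty$. We write $B_r(x)$ for the ball of radius $r$ around $x$ in
$\Z^d$, and $B_r:=B_r(0)$. An edge is \emph{inside} a set if both its endpoints
belong to it. We denote by $\partial A$ the edge boundary of $A$, and we say
that $A$ is \emph{constant} on $V$ if $V\subset A$ or $V\cap A=\emptyset$.

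Let $\phi_\Lambda$ be the wired FK-Ising measure on $E(\Lambda)$, with edge
parameter $1-e^{-2\beta}$. We refer to \cite{G06} for its basic properties and
for the Edwards--Sokal coupling. Given $A$ and an edge configuration, a
\emph{cut} is a set $\gamma\subset\Z^d$ such that
$\gamma\setminus\Lambda=A\setminus\Lambda$ and all the edges of
$\partial\gamma\cap E(\Lambda)$ are closed. If $D_\Lambda(A)$ is the event that
a cut exists, then
$$
e^{-f_\Lambda(A)}=\phi_\Lambda(D_\Lambda(A)).
$$
Thus $f_\Lambda\ge0$. Also, $f_\Lambda$ is additive over the connected
components of $\Lambda$, and changing one boundary spin changes it by at most
$C$. The four functions theorem \cite{AD78} gives
\begin{equation}\label{submod}
f_\Lambda(A\cup A')+f_\Lambda(A\cap A')\le f_\Lambda(A)+f_\Lambda(A').
\end{equation}
Furthermore, for $\Lambda'\subset\Lambda$,
\begin{equation}\label{subadd}
f_\Lambda(A)\le f_{\Lambda'}(A)
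+2\beta\,\big|\partial A\cap\big(E(\Lambda)\setminus E(\Lambda')\big)\big|.
\end{equation}
Indeed, $D_\Lambda(A)$ occurs if $D_{\Lambda'}(A)$ occurs and the edges counted
in \eqref{subadd} are closed. These events are decreasing, so the FKG inequality
and the comparison between boundary conditions apply.

We use two deeper results, both valid for $d\ge3$ and $\beta>\beta_c$.

\smallskip
\noindent\textbf{Slab percolation} (\cite{B05}, see also \cite{P96,S23}).
\emph{There are $\ell$ and $c>0$ such that, for all $n\ge\ell$, any two vertices
of $[0,n]^{d-1}\times[0,\ell]$ are connected with probability at least $c$ under
the free FK-Ising measure of this box.} The result is usually stated for boxes
with two long sides. The form above follows by chaining a bounded number of such
boxes with the FKG inequality.

\smallskip
\noindent\textbf{Exponential mixing} (\cite[Theorem~1.3 and
Corollary~1.4]{DGR20}). \emph{Under the FK-Ising measure of $B_{2n}$ with any
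boundary condition, the law of the edges inside $B_n$ is within $Ce^{-cn}$, in
total variation, of their law under the unique infinite-volume measure.} Under
the latter measure, the origin is in an infinite cluster with probability $m^*$.

\section{Size of the interface}\label{size}

In this section and the next, $2\le R\le L$ are integers and
\begin{equation}\label{box}
\Lambda=\Lambda(R,L):=\Z^d\cap\Big((0,R)\times(0,L)^{d-2}\times[-4dL,4dL)\Big).
\end{equation}
The boundary condition is $H=H(p,t)$, with $p_d=|p|_\infty=1$ and $|t|\le L$.
Let $\langle\cdot\rangle$ be the corresponding Ising expectation, and set
$\eta_x:=1$ on $H$ and $\eta_x:=-1$ off $H$. Write $D:=D_\Lambda(H)$ and
$\Pb:=\phi_\Lambda(\,\cdot\mid D)$, with expectation $\Eb$. By \eqref{subadd}
with $\Lambda'=\emptyset$,
\begin{equation}\label{budget}
\phi_\Lambda(D)\ge\exp(-CRL^{d-2}).
\end{equation}

A \emph{dyadic cube} is a set $Q=rz+[0,r)^d$, where $z\in\Z^d$ and
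$r\in\{1,2,4,\dots,r_*\}$. Here $r_*$ is the least power of two with
$r_*\ge8dL$. We denote by $3Q$ the concentric cube of side $3r$, and so on. Put
$\Pi_j:=\Lambda\cap\{x_1=j\}$. We measure the complexity of a cut $\gamma$ near
$\Pi_j$ by
$$
X_j(\gamma):=\#\big\{\text{dyadic cubes $Q$ meeting $\Pi_j$ such that $\gamma$
is not constant on $3Q$}\big\}.
$$

\begin{proposition}\label{sizeprop}
For every $\varepsilon>0$ there are $C_\varepsilon=C(d,\beta,\varepsilon)$, an
integer $k=k(d,\beta,\varepsilon)$ and two random cuts
$\gamma^-\subset\gamma^+$, defined on $D$, such that
\begin{equation}\label{Xbound}
\Eb\sum_{j=1}^{R-1}X_j(\gamma^\pm)\le C_\varepsilon RL^{d-2}.
\end{equation}
Moreover, if $B_{2k}(x)\subset\Lambda$ for all $x$ in a set $V$, then
\begin{equation}\label{magn}
\sum_{x\in V}\big(m^*-\varepsilon-\eta_x\langle\sigma_x\rangle\big)_+
\le C_\varepsilon RL^{d-2}+2\sum_\pm\Eb\big|(\gamma^\pm\triangle H)\cap V\big|.
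\end{equation}
\end{proposition}

\begin{proof}
Let $k$ be large. In this proof $C$ and $c$ may depend on $k$, while $C_d$
depends only on $d$.

\smallskip
\emph{Step 1: blocks.} The edges of $\partial H\setminus E(\Lambda)$ will be
called \emph{seam edges}. Extend the configuration to $\Z^d$ by declaring the
seam edges closed and all the other edges outside $E(\Lambda)$ open. On $D$
there are then two distinct infinite clusters $\Cl^+$ and $\Cl^-$, which contain
the plus and the minus vertices outside $\Lambda$.

A \emph{block} is a set $b=kz+[0,k)^d$, with $z\in\Z^d$. Two blocks are
\emph{adjacent} if their indices are at distance $1$, and connectedness of sets
of blocks refers to this relation. A block is \emph{mixed} if there is a seam
edge inside $3b$. It is \emph{good} if it is not mixed and the configuration
inside $3b$ has a cluster, the \emph{giant} of $b$, which meets every block of
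$3b$ and contains every open path in $3b$ of diameter at least $k/2$. The other
blocks are \emph{bad}. The giants of adjacent good blocks are connected.

Among any $n$ blocks there are $3^{-d}n$ with disjoint triples. Hence
Lemma~\ref{goodlem} gives, for distinct non-mixed blocks $b_1,\dots,b_n$,
\begin{equation}\label{peierls}
\phi_\Lambda\big(b_1,\dots,b_n\text{ are bad}\bigm|
\text{the edges not inside any }3b_i\big)\le\delta_k^n,
\end{equation}
where $\delta_k\to0$ as $k\to\infty$.

The mixed blocks form a connected set, because $d\ge3$. Let $I$ be the connected
component of bad blocks which contains them, and let $I_0$ be the set of
$b\in I$ such that $3b$ meets $\Lambda$. All the blocks of $I\setminus I_0$ are
mixed. Therefore every component of $I_0$ contains, or is adjacent to, one of
the at most $C_dL^{d-2}$ mixed blocks near $\Lambda$. It follows that $I_0$ has
at most $\exp(C_d(n+L^{d-2}))$ possible values of cardinality $n$. By
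\eqref{budget} and \eqref{peierls} we get
$\Pb(|I_0|=n)\le\exp(CRL^{d-2}-n)$, and so
\begin{equation}\label{I0}
\Eb|I_0|\le CRL^{d-2}.
\end{equation}

\smallskip
\emph{Step 2: the cuts.} We use the following fact \cite{T13}. If $K$ is a
connected set of blocks and $U$ is a component of its complement, then the
blocks of $U$ adjacent to $K$ form a connected set.

Call \emph{region} a component $U$ of the complement of $I$, and identify sets
of blocks with their unions. The blocks of $U$ adjacent to $I$ are good and form
a connected set, so their giants lie in a single cluster $\Gi_U$. A cluster of
diameter at least $k$ which meets both $U$ and its complement passes through one
of these blocks, and hence equals $\Gi_U$. This applies to any cluster which
meets $U$ and another region. It also applies to $\Cl^\pm$, if it meets $U$.

Call $U$ \emph{positive} if $\Gi_U=\Cl^+$, and \emph{negative} if
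$\Gi_U=\Cl^-$. Let $\gamma^-$ be the union of $\Cl^+$ and the clusters which
meet a positive region. Let $\gamma^+$ be the union of $\Cl^+$ and the clusters
which meet a region that is not negative. By the previous paragraph, $\gamma^-$
and $\gamma^+$ are cuts and are constant on each region. Moreover,
$U\subset\gamma^-$ exactly when $U$ is positive, and $U\cap\gamma^+=\emptyset$
exactly when $U$ is negative.

\smallskip
\emph{Step 3: proof of \eqref{Xbound}.} Let $N_r$ be the number of dyadic cubes
$Q$ of side $r$ such that $Q$ meets $\Lambda$ and $3Q$ meets $I$. Then
\begin{equation}\label{XN}
\sum_jX_j(\gamma^\pm)\le\sum_r\min\{r,R\}\,N_r.
\end{equation}
Fix a large $r_0$, depending on $k$. For $r\le r_0$ we have
$N_r\le C(|I_0|+L^{d-2})$. Let $r>r_0$. At most $C(L/r)^{d-2}$ cubes meeting
$\Lambda$ are such that $9Q$ meets a mixed block. Call one of the remaining
cubes \emph{thin} if $7Q$ meets at most $r^{5/4}$ blocks of $I$. At most
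$Cr^{-5/4}|I_0|$ of them are not thin. We claim that each of the remaining cubes
satisfies
\begin{equation}\label{thin}
\Pb(Q\text{ is thin and }3Q\text{ meets }I)\le e^{-cr}\,\Pb(9Q\text{ meets }I).
\end{equation}
Granting this, we have
$\Eb N_r\le C(L/r)^{d-2}+C(r^{-5/4}+e^{-cr})\Eb|I_0|$. Summing over dyadic $r$
in \eqref{XN} and using \eqref{I0}, we obtain \eqref{Xbound}.

To prove \eqref{thin}, suppose that the event on its left-hand side occurs.
Every edge of $\partial\gamma^+$ has an endpoint in $I$. So, for one of the
$r+1$ concentric cubes $B$ with $5Q\subset B\subset7Q$, at most $Cr^{1/4}$ edges
of $\partial\gamma^+$ are inside the inner vertex boundary $S$ of $B$. The
isoperimetric inequality on $S$ has exponent $(d-1)/(d-2)\le2$. Thus $\gamma^+$
is constant on $S$, except at $C\sqrt r$ vertices at most. Consequently, the
following three events occur.
\begin{itemize}
\item[$G_B$:] There is a set $\gamma$ which agrees with $H$ off $\Lambda$, is
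constant on $S$ except at $C\sqrt r$ vertices at most, and is such that all the
edges of $\partial\gamma$ not inside $B$ are closed.
\item[$G'$:] A path of bad blocks, whose triples miss $7Q$, joins a mixed block
to a block meeting $9Q$.
\item[$G''$:] There is a path of at least $cr$ distinct bad blocks whose triples
lie in $5Q$.
\end{itemize}
The events $G_B$ and $G'$ depend only on the edges not inside $B$. Given these
edges, $G''$ has probability at most $e^{-cr}$, by \eqref{peierls}.

On the other hand, on $G_B$ the conditional probability of $D$ is at least
$e^{-C\sqrt r}$. To see this, redefine $\gamma$ on $B\setminus S$ to have its
majority value on $S$. This respects the boundary condition. Indeed, there is no
seam edge inside $B$, so a vertex of $B\setminus\Lambda$ has the same sign as a
whole face of $B$ lying outside $\Lambda$, and that sign is the majority one.
The new set has at most $C\sqrt r$ boundary edges inside $B$, and it is a cut
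once they are closed. Therefore
$$
\phi_\Lambda(G_B\cap G'\cap G'')\le e^{-cr}\phi_\Lambda(G_B\cap G')
\le e^{-cr+C\sqrt r}\phi_\Lambda(D\cap G').
$$
On $G'$ the cube $9Q$ meets $I$. Summing over $B$ and dividing by
$\phi_\Lambda(D)$, we get \eqref{thin}.

\smallskip
\emph{Step 4: proof of \eqref{magn}.} Fix finitely many cubes, and let
$\mathcal E$ be the set of edges inside at least one of them. For any event $G$,
\begin{equation}\label{away}
\Pb(G,\text{ and the cubes miss }I)\le
\sup\phi_\Lambda(G\mid\text{the edges not in }\mathcal E).
\end{equation}
Indeed, if $D$ occurs and the cubes miss $I$, then there is a cut with no
boundary edge in $\mathcal E$. The latter event is contained in $D$ and does not
depend on the edges in $\mathcal E$.

Let $x\in V\cap H$, and suppose that $B_{2k}(x)$ misses $I$, so that it lies in
a region $U$. Call $x$ \emph{shielded} if its block is bad, or if the giant of
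its block is not contained in $\Gi_U$. In the second case, the component of good
blocks containing $x$ is finite and is not adjacent to $I$. So in both cases the
block of $x$ belongs to, or is surrounded by, a finite connected set of bad
blocks outside $I$. The triples of these blocks miss $I$. By \eqref{away} and
\eqref{peierls}, $x$ is shielded with probability at most
$\sum_{n\ge1}(C_d\delta_k)^n\le\varepsilon/4$, if $k$ is large. By \eqref{away}
and exponential mixing, again for large $k$,
$$
\Pb\big(B_{2k}(x)\text{ misses $I$ and $x$ is not connected to distance }k\big)
\le1-m^*+\varepsilon/2.
$$
Let $G_x$ be the event that $B_{2k}(x)$ misses $I$, $x$ is not shielded and
$x\in\gamma^-$. On $G_x$ the region $U$ is positive. Hence $x\notin\Cl^-$, and
$x\in\Cl^+$ as soon as $x$ is connected to distance $k$. We deduce that
\begin{align*}
\langle\sigma_x\rangle&=\Pb(x\in\Cl^+)-\Pb(x\in\Cl^-)
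\ge m^*-\varepsilon/2-2\,\Pb(G_x^c)\\
&\ge m^*-\varepsilon-2\,\Pb(B_{2k}(x)\text{ meets }I)-2\,\Pb(x\notin\gamma^-).
\end{align*}
The case $x\notin H$ is symmetric, with $\gamma^+$ in place of $\gamma^-$.
Summing over $x$ and using \eqref{I0}, we obtain \eqref{magn}.
\end{proof}

\section{An estimate for frozen hyperplanes}\label{freeze}

Let $J\subset\{1,\dots,R-1\}$ be non-empty, and set
$\Pi_J:=\bigcup_{j\in J}\Pi_j$ and $X_J:=\sum_{j\in J}X_j$. For
$\zeta\subset\Pi_J$, put $H^\zeta:=(H\setminus\Pi_J)\cup\zeta$. The next result
turns the trace of a cut into a boundary condition, at a cost proportional to
its complexity. Changing a boundary condition by interpolation is an idea taken
from \cite{B05}.

\begin{proposition}\label{freezeprop}
For every $n\ge1$ and every family $\mathcal Z$ of subsets of $\Pi_J$,
$$
\phi_\Lambda\big(\exists\text{ a cut }\gamma:\ X_J(\gamma)\le n,\
\gamma\cap\Pi_J\in\mathcal Z\big)
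\le\exp\Big(Cn-\min_{\zeta\in\mathcal Z}f_{\Lambda\setminus\Pi_J}(H^\zeta)\Big).
$$
\end{proposition}

\begin{proof}
The \emph{pattern} of $\gamma$ consists of its trace $\gamma\cap\Pi_J$ and, for
each $j\in J$, of the set of cubes counted by $X_j(\gamma)$. The cubes of side
$r_*$ meeting $\Pi_j$ are always counted, and the parent of a counted cube is
counted. Also, $\gamma$ is constant on unit cubes and on the cubes meeting
$\Pi_j$ which are not counted. A pattern can thus be encoded, from the top down,
with a bounded number of bits per counted cube. So there are at most $e^{Cn}$
patterns with $X_J\le n$. Fix one of them, with trace $\zeta$, and let $G$ be
the event that some cut has this pattern. It is enough to bound
$\phi_\Lambda(G)$.

For $x\in\Pi_j$, let $\rho(x)$ be the side of the largest dyadic cube which
contains $x$ and is not counted, with $\rho(x)=0$ if there is none. Every cut
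with the given pattern is constant on $B_{\rho(x)}(x)$. Hence $G$ does not
depend on the edges inside this ball. Since $x$ lies in a counted cube of side
$\max\{2\rho(x),1\}$,
\begin{equation}\label{rho}
\sum_{x\in\Pi_J}(1+\rho(x))^{1-d}\le Cn.
\end{equation}

Let $P_h$ be the Edwards--Sokal measure in $\Lambda$ with plus boundary
condition, tilted by $\exp(h\sum_{x\in\Pi_J}\sigma_x)$. Then
$P_0(G)=\phi_\Lambda(G)$ and
$$
\frac{d}{dh}\log P_h(G)=\sum_{x\in\Pi_J}\big(P_h(\sigma_x\mid G)-P_h(\sigma_x)\big).
$$
Consider the Ising model on $B_{\rho(x)}(x)$ with field $h$ on $\Pi_J$, field
$+\infty$ off $\Lambda$, and zero field elsewhere. Its magnetization at $x$ with
plus boundary condition is at least $P_h(\sigma_x)$. Given the edges not inside
the ball, the spins form a ferromagnet in which the open edges are contracted
and the closed ones are deleted. So, by Griffiths' inequality,
$P_h(\sigma_x\mid G)$ is at least the magnetization with free boundary
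condition. By Lemma~\ref{fieldlem}, the derivative is at least
$-\sum_x\Delta_{\rho(x)}(h)$. Integrating and using \eqref{rho}, we find
$$
\phi_\Lambda(G)\le e^{Cn}\lim_{h\to\infty}P_h(G).
$$
In the limit, the edges of $E(\Lambda\setminus\Pi_J)$ have law
$\phi_{\Lambda\setminus\Pi_J}$. As $G\subset D_{\Lambda\setminus\Pi_J}(H^\zeta)$,
the result follows.
\end{proof}

\section{Proof of Theorem~\ref{main}}\label{mainsec}

In the first three subsections, $p=(p_1,q)$ is any vector of $\Q\times\Q^{d-1}$
with $p_d=|p|_\infty=1$, and nothing is assumed about $\kappa(p)$. The constants
do not depend on $p$. This will allow us to reach irrational directions by
approximation.

\subsection{The free energy of a slab}

Write $Y_t:=\{y\in\Z^{d-1}:q\cdot y+t\ge0\}$. A \emph{profile} is a set
$Y\subset\Z^{d-1}$ which agrees with $Y_0$ where $|q\cdot y|$ is large, and is
invariant under a subgroup $\La$ of finite index in
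$\{z\in\Z^{d-1}:q\cdot z=0\}$. Let $\nu$ be the number of vertical lattice lines
modulo $\La$. The \emph{level} of $Y$ is
$$
\lambda(Y):=\frac{|(Y\setminus Y_0)/\La|-|(Y_0\setminus Y)/\La|}{\nu}.
$$
We have $|\lambda(Y_t)-t|\le1$, and $\lambda(Y_t)=t$ if $t\in q\cdot\Z^{d-1}$.

Let $R\ge2$. Let $A\subset\Z^d$ be a set whose sections at $x_1=0,\dots,R$ are
profiles, and let $Y$ and $Y'$ be the first and the last of these. Define
$$
F_R(Y,Y'):=\lim_{N\to\infty}N^{2-d}f_{\Lambda(R,N)}(A).
$$
The intermediate sections do not matter, since they affect only $O(N^{d-3})$
boundary spins. The limit exists by the usual subadditivity argument: one packs
a large box with periodic translates of a smaller one and applies
\eqref{subadd}. The same packing gives the following bound. Suppose that
$Lq\in\Z^{d-1}$ and that $A$ is invariant under the lattice $\La_L$ spanned by
the vectors $L(e_i-p_ie_d)$, $1<i<d$. Then, for every finite
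$\Lambda'\subset(0,R)\times(0,L)^{d-2}\times\Z$,
\begin{equation}\label{cell}
L^{d-2}F_R(Y,Y')\le f_{\Lambda'}(A)+2\beta s.
\end{equation}
Here $s$ is the number, modulo $\La_L$, of the edges of $\partial A$ which meet
$\{0<x_1<R\}$ but do not meet $\Lambda'+\La_L$.

The function $F_R$ is non-negative, is invariant under simultaneous translations
of $Y$ and $Y'$, and inherits \eqref{submod}. For flat walls we set
$$
\bar F_R(a):=\inf_{t\in\R}F_R(Y_t,Y_{t+a}).
$$
The expression under the infimum has period $1$ in $t$. Changing $t$ by at most
$1$ changes at most one boundary spin on each vertical line. Thus
\begin{equation}\label{offset}
F_R(Y_t,Y_{t+a})\le\bar F_R(a)+C\qquad\text{for all }t.
\end{equation}
Now take the box in \eqref{tau} for the direction $(a/R,q)$, and remove from it
the hyperplanes $x_1\in R\Z$. Each hyperplane has at most $CN^{d-2}$ boundary
edges of the half-space inside it, whatever $a$ is. Hence \eqref{subadd} and
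\eqref{offset} yield
\begin{equation}\label{lower}
\bar F_R(a)\ge R\,\tau(a/R,q)-C\qquad\text{for all }a\in\R.
\end{equation}

\subsection{Averaging of profiles}

\begin{lemma}\label{average}
Let $(Y^i,Y'^i)$, $i=1,\dots,n$, be pairs of profiles, and let $a$ be the
average of the numbers $\lambda(Y'^i)-\lambda(Y^i)$. Then
$$
\frac1n\sum_{i=1}^nF_R(Y^i,Y'^i)\ge\bar F_R(a).
$$
\end{lemma}

\begin{proof}
Let $\La$ be a common lattice of periods, with $\nu$ as above. Let $K$ be an
integer such that all the profiles agree with $Y_0$ where $|q\cdot y|\ge K$. For
a large integer $T$, consider the $\nu nT$ pairs
$$
(Y^i-z,\,Y'^i-z),\qquad 1\le i\le n,\quad z\in\Z^{d-1}/\La,\quad0\le q\cdot z<T.
$$
Let $u(y)$ be the number of these pairs whose first member contains $y$, and
define $u'(y)$ in the same way for the second member. Replacing two pairs by
their union and their intersection preserves $u$ and $u'$, and does not increase
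the sum of the values of $F_R$. Finitely many such operations make the family
nested. Therefore
\begin{equation}\label{sort}
\nu T\sum_{i=1}^nF_R(Y^i,Y'^i)\ge\sum_{j=1}^{\nu nT}F_R\big(\{u\ge j\},\{u'\ge j\}\big).
\end{equation}

Let $\bar\lambda$ be the average of the $\lambda(Y^i)$. As $z$ varies, $y+z$
runs over the classes $w$ with $q\cdot y\le q\cdot w<q\cdot y+T$. Hence
$$
u(y)=\nu n\,(q\cdot y+T+\bar\lambda)\qquad\text{if }K-T\le q\cdot y\le-K.
$$
Above this range $u\ge\nu n(T-2K)$, and below it $u\le2\nu nK$. Since
$|\bar\lambda|\le K$, for $3K\le j/(\nu n)\le T-3K$ we find
$$
\{u\ge j\}=Y_t,\qquad\text{with }t=T+\bar\lambda-j/(\nu n).
$$
In the same way $\{u'\ge j\}=Y_{t+a}$. So the right-hand side of \eqref{sort} is
at least $\nu n(T-6K)\bar F_R(a)$, and we conclude by letting $T\to\infty$.
\end{proof}

\subsection{The cost of flat walls}

We can now show that \eqref{lower} is sharp.

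\begin{proposition}\label{rate}
For all $R\ge2$, we have $\bar F_R(Rp_1)\le R\,\tau(p)+C$.
\end{proposition}

\begin{proof}
Let $L$ be a large multiple of $R$ with $Lp\in\Z^d$. Take $\Lambda=\Lambda(L,L)$
and $H=H(p,0)$, and apply Proposition~\ref{sizeprop} with $\varepsilon=1$. By
\eqref{Xbound}, there is $j_0\in\{1,\dots,R-1\}$ such that the set
$J:=(j_0+R\Z)\cap(0,L)$ satisfies $\Eb X_J(\gamma^+)\le CL^{d-1}/R$. With
$\Pb$-probability at least $1/2$, the variable $X_J(\gamma^+)$ is at most twice
this bound. Proposition~\ref{freezeprop} then provides $\zeta\subset\Pi_J$ with
$$
f_{\Lambda\setminus\Pi_J}(H^\zeta)\le f_\Lambda(H)+CL^{d-1}/R.
$$

Let $A$ be the set which agrees with $H^\zeta$ in $[0,L)^{d-1}\times\Z$ and is
invariant under $L(e_i-p_ie_d)$ for all $i<d$. Let $Y^i$ be its section at
$x_1=j_0+iR$. Then $\lambda(Y^{L/R})-\lambda(Y^0)=Lp_1$. The set
$\Lambda\setminus\Pi_J$ consists of $L/R+1$ boxes, of which the first and the
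last may be empty. Translate the first one by $L(e_1-p_1e_d)$, so that it lies
in the same slab of width $R$ as the last one. Applying \eqref{cell} to each of
the $L/R$ slabs, we obtain
$$
L^{d-2}\sum_{i=1}^{L/R}F_R(Y^{i-1},Y^i)\le
f_{\Lambda\setminus\Pi_J}(H^\zeta)+CL^{d-2}.
$$
By Lemma~\ref{average}, the left-hand side is at least
$L^{d-1}\bar F_R(Rp_1)/R$. It remains to divide by $L^{d-1}/R$ and let
$L\to\infty$.
\end{proof}

\subsection{Localization between two walls}

From now on, the direction in Theorem~\ref{main} is denoted by $\bar p$, and
$\kappa=\kappa(\bar p)\le C$. By symmetry we may assume that $\bar p_d=1$. The
face of $W$ with normal $\bar p$ is orthogonal to $\bar p$, so its width in the
direction $e_d$ is at most the sum of its widths in the other coordinate
directions. After permuting these, we may assume that
\begin{equation}\label{kappa}
\partial_1^+\tau(\bar p)-\partial_1^-\tau(\bar p)\ge\kappa/d.
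\end{equation}
For each $R\ge8$, choose $p\in\Q^d$ with $p_d=|p|_\infty=1$ and
$|p-\bar p|\le1/R$. If $\bar p$ is rational, take $p=\bar p$. For
$\Lambda=\Lambda(R,L)$, put
$$
\Lambda^\circ:=\Z^d\cap\Big([R/4,3R/4]\times[L/4,3L/4]^{d-2}\times[-2dL,2dL]\Big).
$$

\begin{proposition}\label{local}
For every $R\ge8$ there is $L\ge R$ with the following property. If
$\varepsilon>0$, $R\ge R_0(d,\beta,\varepsilon)$ and $|t|\le R$, then the Ising
measure in $\Lambda(R,L)$ with boundary condition $H(p,t)$ satisfies
\begin{equation}\label{localeq}
\sum_{x\in\Lambda^\circ}\big(m^*-\varepsilon-\eta_x\langle\sigma_x\rangle\big)_+
\le\frac{C_\varepsilon}{\kappa}RL^{d-2}.
\end{equation}
\end{proposition}

\begin{proof}
Write $H=H(p,t)$, and let $j\in[R/4,3R/4]$ be an integer. As $p$ is rational,
only finitely many sets $H$ occur. By Proposition~\ref{rate} and \eqref{offset},
we can therefore choose $L\ge R$ with $Lp\in\Z^d$ so that, for all such $H$ and
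$j$,
\begin{equation}\label{upper}
\max\big\{f_\Lambda(H),\,f_{\Lambda\setminus\Pi_j}(H)\big\}\le L^{d-2}(R\,\tau(p)+C).
\end{equation}

Let $\zeta\subset\Pi_j$, and suppose first that $H^\zeta\supset H$. Put
$b:=L^{2-d}|H^\zeta\setminus H|$. Extend $H^\zeta$ periodically under $\La_L$.
Up to errors of at most $1$, its sections at $x_1=0$, $j$ and $R$ have levels
$t$, $t+jp_1+b$ and $t+Rp_1$. We apply \eqref{cell}, Lemma~\ref{average} and
\eqref{lower} on each side of $\Pi_j$. Since $\tau$ is Lipschitz, this gives
$$
L^{2-d}f_{\Lambda\setminus\Pi_j}(H^\zeta)\ge
j\,\tau\Big(p+\frac bj\,e_1\Big)+(R-j)\,\tau\Big(p-\frac b{R-j}\,e_1\Big)-C.
$$
Replacing $p$ by $\bar p$ changes the right-hand side by at most $C$. By
convexity and \eqref{kappa}, it is thus at least $R\,\tau(p)+\kappa b/d-C$. The
same bound holds if $H^\zeta\subset H$, with $b:=L^{2-d}|H\setminus H^\zeta|$.

For a general $\zeta$, apply these bounds to $H^\zeta\cup H$ and
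$H^\zeta\cap H$. By \eqref{submod} and \eqref{upper},
$$
f_{\Lambda\setminus\Pi_j}(H^\zeta)-f_\Lambda(H)
\ge\frac\kappa d\,|H^\zeta\triangle H|-CL^{d-2}.
$$
Hence, by Proposition~\ref{freezeprop}, there is $C_1=C_1(d,\beta)$ such that,
for every integer $n\ge L^{d-2}$,
$$
\Pb\big(\exists\text{ a cut }\gamma:\ X_j(\gamma)\le n,\
\kappa\,|(\gamma\triangle H)\cap\Pi_j|\ge C_1n\big)\le e^{-n}.
$$
Summing over $n$, we see that with $\Pb$-probability at least
$1-2\exp(-L^{d-2})$ every cut satisfies
$$
\kappa\,|(\gamma\triangle H)\cap\Pi_j|\le C_1\big(X_j(\gamma)+L^{d-2}\big).
$$
On the exceptional event we use $|\Pi_j|\le CL^{d-1}$. Summing over $j$ and
recalling \eqref{Xbound}, we get
$\Eb|(\gamma^\pm\triangle H)\cap\Lambda^\circ|\le C_\varepsilon RL^{d-2}/\kappa$.
Now \eqref{localeq} follows from \eqref{magn}, which applies to $V=\Lambda^\circ$
as soon as $R>8k$.
\end{proof}

\subsection{Construction of the Gibbs states}

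For each $R$, take $p$ and $L$ as above. For $t\in\R$, let $\pi_t$ be the Ising
measure in $\Lambda(R,L)$ with boundary condition $H(p,t)$. It is stochastically
non-decreasing in $t$. Given a measure $\pi$, let $\theta_z\pi$ be the law of
$(\sigma_{x+z})_x$ under $\pi$. Set
$$
V_R:=\{z\in\Lambda^\circ:|p\cdot z|\le R/2\},\qquad
\nu_t^R:=\frac1{|V_R|}\sum_{z\in V_R}\theta_z\pi_{t-p\cdot z}.
$$
The measures $\nu^R_t$ are non-decreasing in $t$. For fixed $w\in\Z^d$ we have
$|V_R\triangle(V_R+w)|=o(|V_R|)$. Hence
\begin{equation}\label{covar}
\sup_t\big\|\theta_w\nu_t^R-\nu^R_{t+p\cdot w}\big\|_{TV}\longrightarrow0
\qquad\text{as }R\to\infty.
\end{equation}

Fix $\varepsilon>0$ and $T>0$, and let $R\ge\max\{R_0,2T\}$. We use
monotonicity, the substitution $s=t-p\cdot z$, the estimate \eqref{localeq} and
the bound $|V_R|\ge cR^2L^{d-2}$ to obtain
\begin{align*}
T\big(m^*-\varepsilon-\nu_T^R(\sigma_0)\big)
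&\le\int_0^T\big(m^*-\varepsilon-\nu_t^R(\sigma_0)\big)\,dt\\
&\le\frac1{|V_R|}\int_{-R}^R\ \sum_{z\in\Lambda^\circ\cap H(p,s)}
\big(m^*-\varepsilon-\pi_s(\sigma_z)\big)_+\,ds\le\frac{C_\varepsilon}\kappa.
\end{align*}
Thus $\nu_T^R(\sigma_0)\ge m^*-2\varepsilon$ if
$T\ge C_\varepsilon/(\varepsilon\kappa)$. In the same way,
$\nu^R_{-T}(\sigma_0)\le-m^*+2\varepsilon$.

Along a subsequence, $\nu^R_s$ converges weakly to a measure $\nu_s$ for every
$s\in\Q$. Each $\nu_s$ is a Gibbs state, because the distance from $V_R$ to the
complement of $\Lambda(R,L)$ tends to infinity. Let $\mu_t$ be the monotone
limit of $\nu_s$ as $s\in\Q$ decreases strictly to $t$. These are Gibbs states
which satisfy (i). By \eqref{covar}, and since $p\to\bar p$, we have
$\theta_w\nu_s\le\nu_{s'}$ when $s+\bar p\cdot w<s'$, and
$\theta_w\nu_s\ge\nu_{s'}$ when $s+\bar p\cdot w>s'$. This gives (ii). The
bounds on $\nu^R_{\pm T}(\sigma_0)$ give (iii) for $x=0$, and then for all $x$
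by (ii). Theorem~\ref{main} is proved.\qed

\section{Proof of Theorem~\ref{dob}}\label{dobsec}

We need a comparison between the measure in $\Lambda(R,L)$ and the one in a
cube. It is a variant of \cite[Lemma~1 and Proposition~3]{JL26}, which rest on
the method of \cite{L74,vB75}. We include the short argument.

\begin{lemma}\label{reflect}
Let $\langle\cdot\rangle$ be the Ising measure in $\Lambda(R,L)$ with boundary
condition $H(e_d,0)$. If $x_d\ge0$ and $B_n(x)\subset\Lambda(R,L)$, then
$\langle\sigma_x\rangle-\langle\sigma_{x-e_d}\rangle\le2m_n$.
\end{lemma}

\begin{proof}
Let $v\mapsto\bar v$ be the reflection which exchanges $x$ and $x-e_d$. Consider
the Ising model in a large box invariant under this reflection, with a field
$g$. For $v$ in the upper half, put $s_v:=(\sigma_v+\sigma_{\bar v})/2$ and
$t_v:=(\sigma_v-\sigma_{\bar v})/2$. These variables are coupled to the fields
$g_v+g_{\bar v}$ and $g_v-g_{\bar v}$, which we assume to be non-negative.

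Given the set $U:=\{v:t_v=0\}$, the variables $s$ and $t$ are independent Ising
ferromagnets on $U$ and on its complement. The partition function of a
ferromagnet with non-negative field is a log-supermodular function of its domain
\cite{L74}. The edges across the mirror only contribute a product weight. So the
law of $U$ satisfies the FKG lattice condition. Together with Griffiths'
inequalities, this gives
$$
\operatorname{Cov}(t_x,t_v)\ge0\ge\operatorname{Cov}(t_x,s_v).
$$
Hence the mean of $t_x$ does not decrease if we lower $g_v+g_{\bar v}$ to zero
and raise $g_v-g_{\bar v}$.

Now realize the boundary condition through fields $\pm h$ outside
$\Lambda(R,L)$, with $h\to\infty$. Since $x_d\ge0$, whenever $\bar v$ is outside
$\Lambda(R,L)$ so is $v$, and $v$ carries a plus. Thus $g_v\ge|g_{\bar v}|$.
Lower all the $g_v+g_{\bar v}$ to zero, and raise $g_v-g_{\bar v}$ to infinity
outside $x+[-n,n]^{d-1}\times[-n,n-1]$. In the resulting measure the mean of
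$t_x$ is $m_n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{dob}]
We may assume that $\kappa=\kappa(e_d)>0$. Apply Proposition~\ref{local} with
$p=e_d$, $t=0$, $\varepsilon=m^*/2$, and $R$ large in terms of $n$ and $\kappa$.
Each horizontal layer of $\Lambda^\circ$ has at least $cRL^{d-2}$ vertices. By
\eqref{localeq}, there is $x\in\Lambda^\circ$ with $0\le x_d\le C/\kappa$ and
$\langle\sigma_x\rangle\ge m^*/4$. The magnetizations at the heights $0$ and
$-1$ below $x$ are opposite, by symmetry. Adding up the bounds of
Lemma~\ref{reflect} along the vertical line through $x$, we obtain
$$
m^*/4\le\langle\sigma_x\rangle\le(2x_d+1)\,m_n\le Cm_n/\kappa.\qedhere
$$
\end{proof}

\appendix

\section{Two local estimates}

The first lemma is essentially due to Pisztora \cite{P96}. We give a proof
because we use it up to a wired boundary.

\begin{lemma}\label{goodlem}
Let $\alpha\in(0,1/6]$ and let $Q$ be a cube of side $n$. Consider the FK-Ising
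measure inside $Q$ with any boundary condition, conditioned on any given set of
edges being open. With probability at least $1-Ce^{-cn}$, there is a cluster
which contains every open path of diameter at least $\alpha n$ and meets every
subcube of side at least $2\alpha n$. If $Q$ is $B_r$ or $B_{r+1}$ and
$\alpha=1/20$, we may also require it to contain at least $cr^{d-1}$ vertices of
$B_{r/4}\cap\{x_1=0\}$. The constants may depend on $\alpha$.
\end{lemma}

\begin{proof}
Inside any slab, the conditional law given the other edges dominates the free
measure. Fix two vertices of a hyperplane $\{x_i=a\}$, and reveal the part of
$Q$ in $\{x_i\ge a\}$ in successive layers of thickness $\ell+1$. Whenever the
clusters of both vertices reach the top of the revealed part, slab percolation
joins them in the next layer with conditional probability at least $c$. By a
union bound, outside an event of probability $Ce^{-cn}$, any two open paths
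which cross the same set $\{a\le x_i\le a+\lfloor\alpha n\rfloor\}$ are
connected.

For each $j$, the cube contains $cn$ disjoint slabs orthogonal to $e_j$. In each
of them, two opposite corners are connected with conditional probability at
least $c$. So, outside an event of probability $Ce^{-cn}$, some cluster $K_j$
crosses $Q$ in all the directions other than $e_j$. Both $K_1$ and $K_2$ cross
in the direction $e_3$, so they coincide. This cluster crosses in every
direction, and hence contains every open path of diameter at least $\alpha n$.
By the same argument, every subcube of side at least $2\alpha n$ contains such a
path.

For the last statement, consider $cr$ disjoint slabs of $B_{r/4}$ orthogonal to
$e_2$, and fix a corner in each. Under the free measure of the slab, the number
of vertices of $\{x_1=0\}$ connected to the corner is at most $Cr^{d-2}$ and has
mean at least $cr^{d-2}$. It is thus at least $c'r^{d-2}$ with probability at
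least $c'$. Outside an event of probability $Ce^{-cr}$, this happens in a
positive fraction of the slabs. The corresponding clusters have diameter at
least $\alpha n$, and so they all lie in $K_1$.
\end{proof}

\begin{lemma}\label{fieldlem}
For every integer $r\ge0$ there is a function $\Delta_r\ge0$ on $[0,\infty)$,
with
$$
\int_0^\infty\Delta_r(h)\,dh\le C(1+r)^{1-d},
$$
which has the following property. Let $g:B_r\to[0,\infty]$ be a field with
$g\ge h$ on $\{x_1=0\}$. Let $m^+$ and $m^0$ be the magnetizations at the origin
with plus and with free boundary condition. Then $m^+-m^0\le\Delta_r(h)$.
\end{lemma}

\begin{proof}
By Griffiths' inequality, $m^+-m^0\le1-\tanh h\le2e^{-2h}$. We use this bound
for $h\ge r$ and for bounded $r$. It then suffices to prove that, for large $r$,
\begin{equation}\label{goal}
m^+-m^0\le C\exp(-chr^{d-1})+Ce^{-cr}.
\end{equation}
The plus boundary condition is an additional non-negative field. So the GHS
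inequality \cite{GHS70} shows that $m^+-m^0$ is non-increasing in $g$. We may
therefore assume that $g=h'$ on $T:=B_{r/4}\cap\{x_1=0\}$ and $g=0$ elsewhere,
where $h':=\min\{h,c_0r^{2-d}\}$ and $c_0>0$ is small.

Consider the wired and the free FK-Ising measures at zero field. By exponential
mixing and Lemma~\ref{goodlem}, they can be coupled so that, outside an event of
probability $Ce^{-c_1r}$, they agree inside $B_{r/2}$ and both have a cluster as
in that lemma, with $\alpha=1/20$. For the wired measure we apply the lemma in
$B_{r+1}$, with the edges outside $E(B_r)$ open, so that the large cluster is
the boundary cluster. The two large clusters then have the same trace on
$B_{r/4}$, and the other clusters meeting $B_{r/4}$ coincide.

Hence, outside the exceptional event, the free spin configuration can be coupled
to equal $\xi\sigma$ on $B_{r/4}$. Here $\sigma$ is the plus configuration and
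$\xi$ is an independent fair sign. Let $S:=\sum_{x\in T}\sigma_x$ and
$a_\pm:=\mathbb E\,e^{\pm h'S}$, and note that $a_+\ge1$. Choose $c_0$ so that
$h'|T|\le c_1r/2$. Then
$$
m^+=\frac{\mathbb E[\sigma_0e^{h'S}]}{a_+},\qquad
m^0=\frac{\mathbb E[\sigma_0e^{h'S}]-\mathbb E[\sigma_0e^{-h'S}]}{a_++a_-}
+O(e^{-c_1r/2}),
$$
and so $m^+-m^0\le2a_-/a_++Ce^{-c_1r/2}$.

Given the wired configuration, the conditional expectations of $e^{-h'S}$ and
$e^{h'S}$ have ratio $e^{-2h'N}$, where $N$ is the number of vertices of $T$ in
the boundary cluster. Outside the exceptional event, $N\ge cr^{d-1}$. Hence
$a_-/a_+\le\exp(-ch'r^{d-1})+Ce^{-c_1r/2}$, and \eqref{goal} follows.
\end{proof}

\begin{thebibliography}{MMR92}

\bibitem[AD78]{AD78} R. Ahlswede, D. E. Daykin, \emph{An inequality for the
weights of two families of sets, their unions and intersections}, Z. Wahrsch.
Verw. Gebiete 43 (1978).

\bibitem[AB06]{AB06} F. Auer, V. Bangert, \emph{Differentiability of the stable
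norm in codimension one}, Amer. J. Math. 128 (2006).

\bibitem[vB75]{vB75} H. van Beijeren, \emph{Interface sharpness in the Ising
system}, Comm. Math. Phys. 40 (1975).

\bibitem[B99]{B99} T. Bodineau, \emph{The Wulff construction in three and more
dimensions}, Comm. Math. Phys. 207 (1999).

\bibitem[B05]{B05} T. Bodineau, \emph{Slab percolation for the Ising model},
Probab. Theory Related Fields 132 (2005).

\bibitem[BSS05]{BSS05} T. Bodineau, R. H. Schonmann, S. Shlosman, \emph{3D
crystal: how flat its flat facets are?}, Comm. Math. Phys. 255 (2005).

\bibitem[BEF86]{BEF86} J. Bricmont, A. El Mellouki, J. Fr\"ohlich, \emph{Random
surfaces in statistical mechanics: roughening, rounding, wetting, \dots},
J. Stat. Phys. 42 (1986).

\bibitem[BFL82]{BFL82} J. Bricmont, J.-R. Fontaine, J. L. Lebowitz,
\emph{Surface tension, percolation, and roughening}, J. Stat. Phys. 29 (1982).

\bibitem[CdlL01]{CdlL01} L. A. Caffarelli, R. de la Llave, \emph{Planelike
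minimizers in periodic media}, Comm. Pure Appl. Math. 54 (2001).

\bibitem[CdlL05]{CdlL05} L. A. Caffarelli, R. de la Llave, \emph{Interfaces of
ground states in Ising models with periodic coefficients}, J. Stat. Phys. 118
(2005).

\bibitem[CP00]{CP00} R. Cerf, \'A. Pisztora, \emph{On the Wulff crystal in the
Ising model}, Ann. Probab. 28 (2000).

\bibitem[CT09]{CT09} A. Chambolle, G. Thouroude, \emph{Homogenization of
interfacial energies and construction of plane-like minimizers in periodic media
through a cell problem}, Netw. Heterog. Media 4 (2009).

\bibitem[D72]{D72} R. L. Dobrushin, \emph{Gibbs state describing coexistence of
phases for a three-dimensional Ising model}, Theory Probab. Appl. 17 (1972).

\bibitem[DGR20]{DGR20} H. Duminil-Copin, S. Goswami, A. Raoufi,
\emph{Exponential decay of truncated correlations for the Ising model in any
dimension for all but the critical temperature}, Comm. Math. Phys. 374 (2020).

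\bibitem[DL26]{DL26} T. Durand, P. Lammers, \emph{The BKT transition and surface
tension differentiability}, arXiv:2605.28473.

\bibitem[GHS70]{GHS70} R. B. Griffiths, C. A. Hurst, S. Sherman, \emph{Concavity
of magnetization of an Ising ferromagnet in a positive external field},
J. Math. Phys. 11 (1970).

\bibitem[G06]{G06} G. Grimmett, \emph{The random-cluster model}, Springer, 2006.

\bibitem[JL26]{JL26} J. Jiang, S. Lang, \emph{No roughening transition for the
Ising model on $\Z^d$ with $d\ge4$}, arXiv:2611.27805.

\bibitem[L74]{L74} J. L. Lebowitz, \emph{GHS and other inequalities}, Comm.
Math. Phys. 35 (1974).

\bibitem[LP81]{LP81} J. L. Lebowitz, C.-E. Pfister, \emph{Surface tension and
phase coexistence}, Phys. Rev. Lett. 46 (1981).

\bibitem[L83]{L83} L. Lov\'asz, \emph{Submodular functions and convexity}, in
Mathematical programming: the state of the art, Springer, 1983.

\bibitem[MMR92]{MMR92} A. Messager, S. Miracle-Sol\'e, J. Ruiz, \emph{Convexity
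properties of the surface tension and equilibrium crystals}, J. Stat. Phys. 67
(1992).

\bibitem[M95]{M95} S. Miracle-Sol\'e, \emph{Surface tension, step free energy,
and facets in the equilibrium crystal}, J. Stat. Phys. 79 (1995).

\bibitem[P09]{P09} C.-E. Pfister, \emph{Interface free energy or surface
tension: definition and basic properties}, arXiv:0911.5232.

\bibitem[P96]{P96} \'A. Pisztora, \emph{Surface order large deviations for
Ising, Potts and percolation models}, Probab. Theory Related Fields 104 (1996).

\bibitem[S23]{S23} F. Severo, \emph{Slab percolation for the Ising model
revisited}, arXiv:2312.06831.

\bibitem[T13]{T13} \'A. Tim\'ar, \emph{Boundary-connectivity via graph theory},
Proc. Amer. Math. Soc. 141 (2013).

\end{thebibliography}

\end{document}
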